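\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\setenumerate{label=(\alph*),ref=(\alph*)}

\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
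\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{The number of local systems with bounded ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a finite field $\F_q$ of characteristic $p$, an algebraic closure $k$, and a prime $\ell\neq p$. Let $\bar X$ be a normal, projective, geometrically connected variety of dimension $n$ over $\F_q$, let $X\subset\bar X$ be a smooth dense open subset, and let $D$ be an effective Cartier divisor supported in $\bar X\setminus X$. By a \emph{local system} on $X$ we mean a lisse $\bar\Q_\ell$-sheaf on $X_k$ which is the pullback of a semisimple lisse Weil sheaf on $X$. Isomorphisms are taken over $k$. Thus two irreducible Weil sheaves give the same local system exactly when they differ by a twist by a character of the ground field.

Let $\cE$ be a local system of rank $r$, and let $\varphi:\bar C\to\bar X_k$ be a morphism from a smooth connected projective curve whose image meets $X$. At a point $c\in\bar C$, the sheaf $\varphi^*\cE$ has slopes $\sigma_1,\dots,\sigma_r\ge0$, whose sum is its Swan conductor. As in \cite{EK12,EKS18}, we say that $\cE$ has \emph{ramification bounded by $D$} if $\sum_i\sigma_i\le\ord_c\varphi^*D$ for all $\varphi$ and $c$. We say that it has \emph{slopes bounded by $D$} if $\max_i\sigma_i\le\ord_c\varphi^*D$ for all $\varphi$ and $c$. Write $N_r(D)$ and $N_r^{\rm sl}(D)$ for the numbers of isomorphism classes of rank $r$ local systems satisfying the first and the second condition. By a theorem of Deligne \cite[Thm.~2.1]{EK12} these numbers are finite, and one would like to know how large they are.

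On curves, exact counts with prescribed tame local monodromy have been obtained in many cases from the Langlands correspondence \cite{Dri81,DF13,Del15,Yu23}, and general upper bounds are given in \cite{FKM13}. In higher dimension there is no automorphic side. Finiteness has been reproved and extended there by bounding Betti numbers, in work of Sawin, Forey, Fres\'an and Kowalski \cite{SFFK23} and of Hu and Teyssier \cite{HT25a}. To our knowledge, the order of growth of $\log N_r(mD)$ in $m$ has not been determined when $n\ge2$ and $r\ge2$.

Artin--Schreier--Witt theory produces at least $q^{h^0(D)-1}$ characters with ramification bounded by $D$, where $h^0(D)=\dim H^0(\bar X,\cO(D))$. We show that in dimension at least two, direct sums of these characters already account for the leading term.

\begin{Theorem}\label{thm:main}
Assume that $n\ge2$ and $p>r$. Then, as $m\to\infty$,
\[
\log_qN_r(mD)=h^0(mD)+o(m^n),\qquad
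\log_qN^{\rm sl}_r(mD)=r\,h^0(mD)+o(m^n).
\]
If $D$ is ample with support $\bar X\setminus X$, both errors are $O(m^{n-1/2}\log^2m)$.
\end{Theorem}

In other words, $n!\,m^{-n}\log_qN_r(mD)$ tends to the volume
\[
\vol(D)=\lim_{m\to\infty} n!\,m^{-n}h^0(mD),
\]
whatever the rank. On $\A^n$, for example, the local systems of rank $r$ with Swan conductor at most $m$ are, on the logarithmic scale, as numerous as the polynomials of degree at most $m$. No assumption is made on the singularities of the boundary. For irreducible sheaves we obtain the following.

\begin{Corollary}\label{cor:irr}
Assume that $n\ge2$, $p>r$ and $\vol(D)>0$. Up to twist, the number of irreducible lisse Weil sheaves of rank $r$ on $X$ with slopes bounded by $mD$ is
\[
q^{(r\vol(D)+o(1))\,m^n/n!}.
\]
\end{Corollary}

The idea of the proof is to record a local system by its restriction to one curve, cut out by hypersurfaces of degree about $\sqrt m$, together with finite jets of its wild characters at the points where the curve meets the boundary. Section~\ref{sec:loc} counts the jets, which give the main term. Section~\ref{sec:glob} shows that these data determine the local system, and that the number of restrictions to the curve is negligible. The curve has to avoid the boundary points at which the inertia group grows. We bound the number of such points in terms of the fierce ramification index, the invariant which Esnault, Kindler and Srinivas \cite{EKS18} showed to be controlled by the rank and the conductor.

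Our use of a curve with neighbourhoods of its points at infinity is in the spirit of Bost's Lefschetz theorem \cite{Bos99}. Lefschetz theorems for bounded ramification, which concern monodromy groups, are proved in \cite{ES21,HT25b}. The other tools we borrow are credited where they are used.

\section{Local arguments}\label{sec:loc}

From now on $n\ge2$ and $p>r$.

We start with the filtration of Brylinski and Kato on Witt vectors \cite{Bry83,Kat89}. Let $B$ be an $\F_p$-algebra with a function $\deg:B\to\R\cup\{-\infty\}$ such that $\deg(ab)\le\deg a+\deg b$ and $\deg(a+b)\le\max(\deg a,\deg b)$. For $f=(f_0,\dots,f_{s-1})\in W_s(B)$ put
\[
\|f\|=\max\bigl(0,\ \max_ip^{s-1-i}\deg f_i\bigr).
\]
The Witt polynomials are isobaric, so $\|f\pm g\|\le\max(\|f\|,\|g\|)$. In particular
\begin{equation}\label{eq:F}
\|(F-1)y\|=p\|y\|\qquad\text{if $-\deg$ is a valuation.}
\end{equation}
We write $\chi_f$ for the Artin--Schreier--Witt character of $f$. It takes values in $\Q_p/\Z_p$, which we identify with the group of $p$-power roots of unity in the coefficient field. Putting a zero in front of $f$ changes neither $\chi_f$ nor $\|f\|$. If $B=\Omega((\tau))$ with $\Omega$ algebraically closed and $\deg$ is the pole order, the classical conductor formula (see \cite{Bry83,Gar02}) gives
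\begin{equation}\label{eq:swan}
\parbox{.8\textwidth}{$\Sw(\chi_f)\le\|f\|$, with equality if $\|f\|$ is attained at a single index $i$ and $p\nmid\deg f_i$.}
\end{equation}

\begin{Lemma}\label{lem:red}
Let $B'\subset B$ be a subring and $B''\subset B$ a subset. Assume that every $b\in B$ can be written as $b''+b'+c^p-c$ with $b''\in B''$, $b'\in B'$, $c\in B$, and with $\deg b'$ and $p\deg c$ at most $\max(0,\deg b)$. Then every $f\in W_s(B)$ is congruent modulo $W_s(B')+(F-1)W_s(B)$ to a vector $g$ with coordinates in $B''$ and $\|g\|\le\|f\|$.
\end{Lemma}

\begin{proof}
For $i=0,\dots,s-1$ in turn, decompose the $i$-th coordinate of the current vector and subtract $V^i([b']+[c^p]-[c])$. This replaces that coordinate by $b''$, keeps the earlier ones, and does not increase $\|\cdot\|$.
\end{proof}

Let $\kappa\subset k$ be a finite field, $R=\kappa[[x_1,\dots,x_{n-1},t]]$ and $\Pi=\pi_1(R[1/t])$. A \emph{tame extension} of $R$ is a ring $R'=\kappa'[[x,v]]$ with $\kappa'/\kappa$ finite and $v^\varepsilon=\zeta t$, where $\zeta\in\kappa'^\times$ and $p\nmid\varepsilon$. On $R'[1/t]$ we let $\deg$ be the pole order, normalized by $\deg t^{-1}=1$. Let $\Pi^w\subset\Pi$ be the intersection of the subgroups given by the tame extensions. Then $\Pi/\Pi^w$ is the tame Galois group of $\kappa((t))$.

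\begin{Definition}
A continuous representation $\rho:\Pi\to\GL_r(\bar\F_\ell)$ is \emph{good} if $\rho(\Pi^w)$ is a $p$-group.
\end{Definition}

Let $\rho$ be good. The irreducible representations of a $p$-group have $p$-power dimension and $p>r$, so $\rho|_{\Pi^w}$ is a sum of characters $\chi_1,\dots,\chi_r$. They are permuted by $\Pi$. The stabilizer $\Pi'$ of one of them corresponds to a tame extension $R'$. As $\Pi'/\Pi^w$ has $p$-cohomological dimension one, the character extends to $\Pi'$, hence comes from a Witt vector over $R'[1/t]$.

Call a monomial $x^\alpha v^{-\beta}$ \emph{reduced} if $\beta>0$ and $(\alpha,\beta)\notin p\Z^n$, and call a Witt vector reduced if its coordinates involve only reduced monomials. Vectors in $W_s(R')$ give characters which are trivial on $\Pi^w$. So Lemma~\ref{lem:red} with $B'=R'$ allows us to take our vector reduced. Choosing one character in each orbit, with multiplicity, we obtain a \emph{presentation}
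\begin{equation}\label{eq:pres}
\rho|_{\Pi^w}\cong\bigoplus_\nu(\Ind\chi_{f_\nu})|_{\Pi^w},\qquad\sum_\nu[R_\nu:R]=r,
\end{equation}
where $f_\nu$ is a reduced vector over $R_\nu[1/t]$ for a tame extension $R_\nu$. Let $\lambda_1,\dots,\lambda_r$ be the numbers $\|f_\nu\|$, each repeated $[R_\nu:R]$ times. Put $\varpi=t^{1/r!}$. Over $k[[x,\varpi]][1/t]$, the character $\chi_i$ is given by a conjugate $f^{(i)}$ of one of the $f_\nu$. This vector is reduced, and $\|f^{(i)}\|=\lambda_i$.

We say that $\rho$ has \emph{level at most $d$} if it has a presentation with $\sum_i\lambda_i^n\le d^n$. A non-zero coordinate of a reduced vector has degree at least $1/r!$. So if $d\ge1$, all the vectors can be taken of the length $s$ defined by
\begin{equation}\label{eq:s}
p^{s-1}\le r!\,d<p^s .
\end{equation}

\begin{Lemma}\label{lem:level}
Let $\rho$ be good. Assume that on every arc $x_i=\tau^{w_i}$, $t=\tau^{w_0}$, with all $w_i\ge1$, the slopes of $\rho$ satisfy $\sum_i\sigma_i^n\le(dw_0)^n$. Then $\rho$ has level at most $d$.
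\end{Lemma}

\begin{proof}
Take any presentation, with vectors of a common length $s$. If $\lambda_i>0$, let $\Gamma_i\subset\Z^n$ be the set of points $p^{s-1-j}(\alpha,\beta)$, where $x^\alpha\varpi^{-\beta}$ occurs in the $j$-th coordinate of $f^{(i)}$. Since the monomials are reduced, a point of $\Gamma_i$ determines $(j,\alpha,\beta)$. The largest last coordinate of a point of $\Gamma_i$ is $r!\lambda_i$.

Choose $w^0\in\R_{>0}^{n-1}$ with rationally independent entries. Among the points $(a,r!\lambda_i)$ of $\Gamma_i$, exactly one minimizes $w^0\cdot a$. Let $x^{\alpha_i}\varpi^{-\beta_i}$ be its monomial. The same point is the unique minimizer for every $w$ in an open cone around $w^0$. As $r<p$ hyperplanes do not cover $\F_p^n$, we can find an integral $w$ in this cone and a residue class of integers $M$ modulo $p$ such that $p\nmid M\beta_i-w\cdot\alpha_i$ for all $i$ with $\lambda_i>0$.

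For large $M$ in this class, the chosen point is the unique maximizer on $\Gamma_i$ of $(a,b)\mapsto Mb-w\cdot a$. By \eqref{eq:swan}, on the arc $x_j=\tau^{w_j}$, $\varpi=\tau^M$, the character $\chi_i$ has slope $r!M\lambda_i-O(1)$. Here $w_0=r!M$. Letting $M\to\infty$ gives $\sum_i\lambda_i^n\le d^n$.
\end{proof}

Let $\theta\ge1$ be an integer. A \emph{$\theta$-arc} is a continuous homomorphism $R\to\Omega[[t]]$, with $\Omega$ an algebraically closed field, which fixes $t$ and sends each $x_i$ into $t^\theta\Omega[[t]]$. Two representations of $\Pi$ are \emph{$\theta$-equivalent} if, for every $\theta$-arc, their restrictions to the wild inertia group of $\Omega((t))$ are isomorphic.

\begin{Proposition}\label{prop:jets}
Let $d\ge1$. The good representations of rank $r$ and level at most $d$ fall into at most
\[
c(r)\,d^{\,r}\,|\kappa|^{(d+rn\theta)^n/(n!\,\theta^{n-1})}
\]
classes for $\theta$-equivalence, where $c(r)$ depends only on $r$.
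\end{Proposition}

\begin{proof}
The group $\Pi/\Pi^w$ has two topological generators. Hence there are at most $c(r)d^r$ choices for the extensions $R_\nu$ and the numbers $\|f_\nu\|$ in \eqref{eq:pres}. Fix them, and consider one vector $f$ over $R'[1/t]$, where $R'=\kappa'[[x,v]]$ and $v^\varepsilon=\zeta t$. Put $\lambda=\|f\|$.

Let $B'\subset R'[1/t]$ be the subring of series whose monomials $x^\alpha v^{-\beta}$ all satisfy $\beta\le\varepsilon\theta|\alpha|$. Let $B''$ be the $\kappa'$-span of the reduced monomials with $\beta>\varepsilon\theta|\alpha|$. Lemma~\ref{lem:red} applies and replaces $f$ by a vector $g$. On every branch of $R'$ above a $\theta$-arc, the elements of $B'$ become integral, so $\chi_f$ and $\chi_g$ agree there. As wild inertia maps into $\Pi^w$, the list of the vectors $g$ determines the class of $\rho$.

The coefficients of $g$ are indexed by triples $(j,\alpha,\beta)$. The map $(j,\alpha,\beta)\mapsto p^{s-1-j}(\alpha,\beta)$ embeds these into the set of $(a,b)\in\Z_{\ge0}^{n-1}\times\Z$ with $\varepsilon\theta|a|<b\le\varepsilon\lambda$. The size of this set is
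\[
\varepsilon\sum_a(\lambda-\theta|a|)_+\le\varepsilon\int_{\R_{\ge0}^{n-1}}(\lambda+n\theta-\theta|y|)_+\,dy
=\frac{\varepsilon(\lambda+n\theta)^n}{n!\,\theta^{n-1}},
\]
where $|\cdot|$ is the sum of the coordinates. We have $|\kappa'|^\varepsilon=|\kappa|^{[R':R]}$, and $\sum_i(\lambda_i+n\theta)^n\le(d+rn\theta)^n$ by Minkowski's inequality. The bound follows.
\end{proof}

We need two more estimates. Both will enter the final count only through their logarithms.

\begin{Lemma}\label{lem:jump}
Let $\rho$ be good of level at most $d$, with $d\ge1$ and $s$ as in \eqref{eq:s}. Let $h$ be a finite tuple of variables, and let $\xi_1,\dots,\xi_{n-1}\in tk[h][[t]]$ be series in which the coefficient of $t^b$ has degree at most $b$. There is a non-zero $J\in k[h]$ of degree at most $r^2dp^{s^2}$ such that the Swan conductor of $\End\rho$ on the arc $x=\xi(h,t)$ is the same for all geometric points $h$ with $J(h)\ne0$.
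\end{Lemma}

\begin{proof}
The Swan conductor in question is $1/r!$ times the sum of those of the characters $\chi_i\chi_{i'}^{-1}$ over $\Omega((\varpi))$. So we treat one such character and then multiply the $r^2$ polynomials obtained.

Give $h^\alpha\varpi^{-\beta}$ the degree $|\alpha|+\beta/r!$, and let $B\subset k[h^{1/p^\infty}]((\varpi))$ be the ring of series of degree $<\infty$. Since $\deg\xi_j\le0$, the pullback $f$ of $f^{(i)}-f^{(i')}$ lies in $W_s(B)$ and $\|f\|\le d$. Apply Lemma~\ref{lem:red}, taking for $B'$ the series without pole and for $B''$ the finite sums $\sum a_\beta\varpi^{-\beta}$ over $\beta>0$ prime to $p$.

All pole orders which occur are at most $r!d<p^s$, so each of the $s$ steps extracts roots of order at most $p^s$. The coefficients $a_{j,\beta}$ of the coordinates $g_j$ therefore lie in $k[h^{1/p^{s^2}}]$ and have degree at most $d$. By \eqref{eq:swan}, the Swan conductor at $h$ is the largest $p^{s-1-j}\beta$ with $a_{j,\beta}(h)\neq0$, or zero if there is none. Take the $p^{s^2}$-th power of the non-zero $a_{j,\beta}$ for which $p^{s-1-j}\beta$ is largest, or take $1$ if $g=0$.
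\end{proof}

The \emph{fierce ramification index} of a Galois cover along a divisor is the inseparable degree of the residue field extension. It is bounded in terms of the rank and the conductor in \cite{EKS18}. We need a polynomial bound, which is easy to obtain under our hypothesis on $p$.

\begin{Lemma}\label{lem:fierce}
Let $\rho$, $d$ and $s$ be as in Lemma~\ref{lem:jump}. Along $t=0$, the cover defined by $\rho$ has fierce ramification index at most $(p\,r!\,d)^r$, and its different divides $t^{1+rsp\lceil d\rceil}$.
\end{Lemma}

\begin{proof}
The cover is dominated by one obtained from a tame extension by adjoining solutions $y$ of the $r$ equations $(F-1)y=f^{(i)}$. This second step has degree at most $p^{rs}$, which gives the first bound.

By \eqref{eq:F}, each coordinate $y_j$ has degree at most $d$. Adjoin the coordinates one at a time. Each non-trivial step is an Artin--Schreier extension generated by the integral element $t^{\lceil d\rceil}y_j$, whose conjugates differ from it by $\F_p\,t^{\lceil d\rceil}$. So its different divides $t^{(p-1)\lceil d\rceil}$. The different of the tame step divides $t$.
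\end{proof}

\section{Global arguments}\label{sec:glob}

We first assume that $Z=\bar X\setminus X$ is the support of an effective ample Cartier divisor $A$. Over $k$ write $A=\sum_ja_jZ_j$ with $Z_j$ irreducible. Fix a dense open subset $Z^\circ\subset Z$ along which $\bar X$ and $Z$ are smooth, and real numbers $d_j\ge0$ which agree on conjugate components. Let $\cS(m)$ be the set of isomorphism classes of rank $r$ local systems such that
\[
\Bigl(\sum_i\sigma_i^n\Bigr)^{1/n}\le md_j\ord_c\varphi^*Z_j
\]
for all $\varphi$ and $c$ as in the introduction with $\varphi(c)\in Z^\circ\cap Z_j$. Implied constants may depend on $r$ and on these data, but not on $m\ge2$ or on the local system.

\begin{Theorem}\label{thm:upper}
One has
\[
\log_q|\cS(m)|\le\frac{m^n}{n!}\sum_j\frac{d_j^{\,n}}{a_j^{n-1}}(A^{n-1}\cdot Z_j)+O(m^{n-1/2}\log^2m).
\]
\end{Theorem}

The sum is unchanged when $A$ is replaced by a multiple. We may therefore assume that $\cO(A)$ is a tensor product of two very ample line bundles. We may also assume that there are $u_1,\dots,u_n\in H^0(\bar X,\cO(A))$, viewed as functions on $X$, such that
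\[
\psi=(1:u_1:\dots:u_n):\bar X\to\P^n
\]
is a finite morphism and $Z$ is generically \'etale over the hyperplane at infinity $H$.

To arrange this, fix a closed point of $Z^\circ$ on each component of $Z$. Choose successively $n$ sections of powers of $\cO(A)$ with large exponents prime to $p$. The first is to be invertible at the fixed points, and the others are to form regular parameters of $Z$ there. None is to vanish on a component of the common zero locus in $Z$ of its predecessors. Then raise the sections to powers prime to $p$ to make their degrees equal.

Identify $H\cap\{u_n\ne0\}$ with $\A^{n-1}$. Fix a dense open $H^\circ\subset\A^{n-1}$ over which $Z$ is \'etale and contained in $Z^\circ$.

Let $\cE\in\cS(m)$. After twisting the irreducible summands of a Weil sheaf which gives $\cE$, we may assume that this sheaf is \'etale and pure of weight zero \cite[Prop.~4.3, Cor.~4.5]{EK12}. Hence the restriction of $\cE$ to a smooth curve is semisimple \cite[3.4.1]{Del80}, and so is again a local system in our sense. Choose a lattice, and let $\rho_\cE:\pi_1(X)\to\GL_r(\bar\F_\ell)$ be its reduction. Slopes on curves are unchanged by reduction, and this applies to tensor products as well.

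A closed point $z\in Z^\circ$, or a geometric point above it, is \emph{good for $\cE$} if the restriction of $\rho_\cE$ to $\hat\cO_{\bar X,z}[1/t]$ is good, where $t$ is an equation of $Z$. For regular parameters $(x,t)$ in $\cO_{\bar X,z}$, the arcs of Lemma~\ref{lem:level} are germs of algebraic curves. So at a good point of $Z_j$ the level is at most $md_j$, for any such parameters. We apply the results of Section~\ref{sec:loc} with $d=md_j+1$.

\begin{Proposition}\label{prop:good}
Let $\cE\in\cS(m)$, and let $T\subset k$ be a finite set. At most $m^{O(1)}|T|^{n-2}$ points of $T^{n-1}\cap H^\circ$ lie under a point which is not good for $\cE$.
\end{Proposition}

\begin{proof}
We work over $k$. Let $G=\rho_\cE(\pi_1(X_k))$, and let $\pi:Y\to\bar X_k$ be the normalization of $\bar X_k$ in the corresponding cover. Let $I_j$ be the inertia group of a component of $\pi^{-1}(Z_j)$. It is an extension of a cyclic group of order prime to $p$ by a $p$-group.

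The stabilizer of a point above $z\in Z^\circ\cap Z_j$ contains a conjugate of $I_j$. So $\pi^{-1}(z)$ has either $|G|/|I_j|$ points or at most half as many. The first case holds for general $z$. In that case the local monodromy group at $z$ is $I_j$. A cyclic cover of degree prime to $p$ of the strict localization at $z$, \'etale off $t=0$, is given by a root of $t$. Hence $z$ is good.

Let $\delta_j$ be the order of the different above $Z_j$, divided by the ramification index. Applying Lemma~\ref{lem:fierce} at one good point of each $Z_j$, we see that all the $\delta_j$ and all the fierce ramification indices are at most $m^{O(1)}$. Now fix $j$, and put $E=\pi^{-1}(Z_j)_{\rm red}$ and $L=\pi^*\cO(A)$. Let $k(E)$ be the product of the function fields of the components of $E$.

\begin{Claim}
There is an integer $b\le m^{O(1)}$ such that the functions $\gamma/u_n^b$, for $\gamma\in H^0(Y,L^b)$, span $k(E)$ over $k(H)$.
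\end{Claim}

\begin{proof}
We use the trace of Frobenius, following \cite{Smi97,Kee08}. Independently of $\cE$, choose a rational $n$-form $\omega$ on $\bar X_k$ of order zero along $Z_j$. Choose also sections $\gamma_1,\gamma_2$ of some $\cO(aA)$, of orders $1$ and $0$ along $Z_j$, such that $\gamma_2$ vanishes on the other components of $Z$ and on the divisor of zeros of $\omega$.

By means of $\pi^*\omega$, write the reflexive canonical sheaf as $\omega_Y=\cO_Y(K)$. Let $E'$ be a prime divisor of $Y$, with ramification index $\varepsilon$ over $\bar X_k$. The multiplicity of $K$ along $E'$ is $\varepsilon\delta_j$ if $E'\subset E$. It is at most $\varepsilon\delta$ if $\gamma_2$ vanishes on $E'$, for a suitable integer $\delta$ with $\delta_j\le\delta\le m^{O(1)}$. In all other cases it is at most $0$.

For $Q=p^\nu>|G|$, put $\gamma=\gamma_1^{\lceil Q\delta_j\rceil}\gamma_2^{2Q\delta-\lceil Q\delta_j\rceil}$, and consider
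\[
F^\nu_*\omega_Y\xrightarrow{\ \gamma\ }F^\nu_*(\omega_Y\otimes L^{2a\delta Q})\xrightarrow{\ \Tr\ }\omega_Y\otimes L^{2a\delta}.
\]
At the generic point of $E'$, the image consists of the sections vanishing to order at least $\lfloor\ord_{E'}(\gamma)/Q\rfloor$, as the formula for the Cartier operator in local coordinates shows. This order is at least the multiplicity of $K$, with equality if $E'\subset E$. Since $Y$ is normal, we obtain a map
\[
F^\nu_*\omega_Y\otimes L^{n+1}\to L^b,\qquad b=2a\delta+n+1,
\]
which is surjective at the generic points of $E$.

For large $\nu$, Serre vanishing gives $H^i(Y,\omega_Y\otimes L^{Q(n+1-i)})=0$ for $1\le i\le n$. So the direct image of the source on $\P^n$ is $0$-regular, hence globally generated. The claim follows.
\end{proof}

Let $f$ be the fierce ramification index along $Z_j$. The $f$-th powers of the functions in the claim span the maximal \'etale $k(H)$-subalgebra of $k(E)$. Its dimension is $M=(A^{n-1}\cdot Z_j)|G|/|I_j|$. Choose a basis $y_1,\dots,y_M$ among these powers. Using the trace of this \'etale algebra, put
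\[
\Delta=\det\bigl(\Tr(y_iy_{i'})\bigr).
\]
By integrality, each entry comes from a section of $\cO_H(2bf)$. Thus $\Delta$ is a non-zero polynomial on $\A^{n-1}$ of degree at most $2bfM$.

The trace is the sum of the $M$ homomorphisms from $k(E)$ to an algebraic closure of $k(H)$. At a point $w\in\A^{n-1}(k)$, each of them specializes, on integral elements, to evaluation at a point of $E$ above $w$. So the rank of the matrix at $w$ is at most the number of points of $E$ above $w$.

If $w\in H^\circ$ lies under a point of $Z_j$ which is not good, this number is at most $M-\mu$, where $\mu=|G|/(2|I_j|)$. Hence $\Delta$ has multiplicity at least $\mu$ at $w$. By the Schwartz--Zippel lemma with multiplicities \cite[\S2]{DKSS13}, the multiplicities of $\Delta$ at the points of $T^{n-1}$ add up to at most $\deg\Delta\cdot|T|^{n-2}$. The number of such $w$ in $T^{n-1}$ is therefore at most $4bf(A^{n-1}\cdot Z_j)|T|^{n-2}$. Summing over $j$ gives the proposition.
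\end{proof}

We next construct the curves. Fix a point $o\in X(k)$. Let $e\ge3$, and let $P_1,\dots,P_{n-1}$ be monic irreducible polynomials of degree $e$ over $\F_q$. Assume that the product $\Sigma\subset\A^{n-1}(k)$ of their zero sets lies in $H^\circ$. Put $g_i=u_n^eP_i(u_i/u_n)$. Let $S$ be the affine space of tuples
\[
h=(h_1,\dots,h_{n-1})\in H^0(\bar X_k,\cO(A))^{n-1}\quad\text{with}\quad h_i(o)=g_i(o).
\]
It is defined over the residue field of $o$, and its dimension does not depend on $e$. Let $\bar C_h$ be the common zero scheme of the sections $g_i-h_i$ of $\cO(eA)$, and put $C_h=\bar C_h\cap X$.

\begin{Lemma}\label{lem:curves}
\begin{enumerate}
\item The set $\bar C_h\cap Z$ is $\psi^{-1}(\Sigma)$, and has $e^{n-1}(A^{n-1}\cdot Z_j)$ points on $Z_j$. At such a point, take the parameters $x_i=P_i(u_i/u_n)$ and an equation $t$ of $Z$. Then $\bar C_h$ is a $\theta_j$-arc $x=\xi(h,t)$, with $\theta_j=(e-1)a_j$ and $\xi$ as in Lemma~\ref{lem:jump}.
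\item For $h$ outside a hypersurface of degree $e^{O(1)}$, the scheme $\bar C_h$ is a smooth connected curve of genus $O(e^{2n-2})$.
\item For the geometric generic point $\bar\eta$ of $S$, the map $\pi_1(C_{\bar\eta})\to\pi_1(X_k)$ is surjective.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) As sections of $\cO(eA)$, the $h_i$ vanish on $Z$, which gives the first assertion. Near a point of $\psi^{-1}(\Sigma)$ the equations are
\[
x_i=h_i/u_n^e=t^{\theta_j}l_i(h;x,t),
\]
where $l_i$ is regular and of degree at most one in $h$. Solving by iteration from $x=0$ gives $\xi$, with the stated bound on its coefficients.

(b) By (a), $\bar C_h$ is smooth along $Z$. For general $h$ it is smooth at $o$. At any other point of $X$, the $1$-jets of the $h_i$ are arbitrary, so failure of the Jacobian criterion at that point imposes $(n-1)+2$ conditions on $h$. Hence the general member is a smooth curve.

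The pairs consisting of $h$ and a point of $C_h$ where the criterion fails are cut out in $X\times S$ by equations of degree $O(e)$. By B\'ezout's inequality \cite[Ex.~12.3.1]{Ful98}, their image in $S$ lies in a hypersurface of degree $e^{O(1)}$. A section of an irreducible projective $n$-fold by $n-1$ hyperplanes is connected \cite[Thm.~2.1]{FL81}. The genus is at most the square of the degree $e^{n-1}A^n$.

(c) The pairs $(x,h)$ with $x\in C_h\setminus\{o\}$ form an affine bundle over $X_k\setminus\{o\}$. So $\pi_1(C_\eta)\to\pi_1(X_k)$ is surjective. The source is generated by $\pi_1(C_{\bar\eta})$ and the image of the section $o$, and this image maps trivially to $\pi_1(X_k,o)$.
\end{proof}

\begin{Proposition}\label{prop:rigid}
Let $\cE,\cE'\in\cS(m)$. Assume that $\rho_\cE$ and $\rho_{\cE'}$ are $\theta_j$-equivalent at each point of $\psi^{-1}(\Sigma)\cap Z_j$, for all $j$. Let $h\in S(k)$ be such that $\bar C_h$ is a smooth curve and $\End\cE$ has the same Swan conductors on $C_h$ as on $C_{\bar\eta}$. If $\cE|_{C_h}\cong\cE'|_{C_h}$, then $\cE\cong\cE'$.
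\end{Proposition}

\begin{proof}
We use the semicontinuity theorem of Deligne and Laumon \cite[Thm.~2.1.1, Cor.~2.1.2]{Lau81}. It concerns a lisse sheaf $\cF$ on the complement of disjoint sections in a smooth proper family of curves. The sum of the Swan conductors of $\cF$ on the fibres is constructible and lower semicontinuous, and over an open set on which it is constant, the compactly supported direct images of $\cF$ are lisse.

Let $\cF$ be one of $\cE\otimes\cE^\vee$, $\cE\otimes\cE'^\vee$ and $\cE'\otimes\cE'^\vee$. By Lemma~\ref{lem:curves}(a), these three sheaves have the same Swan conductors on every member of the family. So the theorem applies to each of them on a neighbourhood of $h$, and
\[
\dim H^2_c(C_h,\cF)=\dim H^2_c(C_{\bar\eta},\cF).
\]
The left side is the same for the three sheaves. By duality and Lemma~\ref{lem:curves}(c), we get
\[
\dim\Hom(\cE,\cE)=\dim\Hom(\cE,\cE')=\dim\Hom(\cE',\cE')
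\]
on $X_k$. Both sheaves are semisimple. If $\mu_i$ and $\mu_i'$ are the multiplicities of the simple objects in them, these equalities give $\sum_i(\mu_i-\mu_i')^2=0$.
\end{proof}

The restrictions to $C_h$ are counted by the standard bound on the support of cusp forms, which goes back to Harder \cite{Har74}.

\begin{Lemma}\label{lem:count}
Let $C$ be a smooth geometrically connected curve over $\F_Q$. Let $b\ge1$ bound its genus and its number of geometric points at infinity. The number of rank $r$ local systems on $C$ with total Swan conductor at most $b$ is $Q^{O(b)}$, with a constant depending only on $r$.
\end{Lemma}

\begin{proof}
It suffices to count, for each rank, the irreducible Weil sheaves up to twist. The Artin conductor $\mathfrak n$ has degree $O(b)$ and is supported at infinity, so there are $2^{O(b)}$ choices for it. After a twist, the determinant is trivial on a fixed id\`ele of degree one. By \cite[Thm.~VI.9, Cor.~VII.5]{Laf02}, distinct sheaves then correspond to distinct cuspidal automorphic representations of $\GL_r$ of conductor $\mathfrak n$. Each has a non-zero vector fixed by the principal congruence subgroup of level $\mathfrak n$ \cite{JPSS81}. We obtain linearly independent cusp forms on the set of rank $r$ vector bundles $V$ on the compactification $\bar C$, with $0\le\deg V<r$ and with a trivialization along $\mathfrak n$. It remains to bound the size of their support.

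Suppose two consecutive Harder--Narasimhan slopes of $V$ differ by more than $2b+\deg\mathfrak n$. By Serre duality, the corresponding subbundle $V'$ satisfies $H^1(\bar C,\mathcal Hom(V/V',V')(-\mathfrak n))=0$. The value of a form at $V$ then equals its constant term along $V'$, which is zero. So on the support all these slopes are $O(b)$.

After tensoring with a fixed line bundle of degree $O(b)$, such a bundle is globally generated. Its dual is then a subsheaf of $\cO^r$ of colength $l=O(b)$. The number of subsheaves of colength $l$ is the coefficient of $z^l$ in $\prod_{i=0}^{r-1}\zeta(Q^iz)$, where $\zeta$ is the zeta function of $\bar C$. Evaluating at $z=Q^{-r-1}$ and using Weil's bound, we see that this is at most $Q^{(r+1)l}\zeta(Q^{-2})^r=Q^{O(b)}$. Each bundle has $Q^{O(b)}$ trivializations along $\mathfrak n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $m$ be large and $e=\lceil\sqrt m\rceil$. Let $T$ be the set of elements of degree $e$ over $\F_q$, so that $|T|\ge q^e/2$. Then $T^{n-1}$ is the disjoint union of $(|T|/e)^{n-1}$ products $\Sigma$ of Galois orbits. For a given $\cE$, Proposition~\ref{prop:good} shows that at most $m^{O(1)}|T|^{n-2}$ points of $T^{n-1}$ lie outside $H^\circ$ or under a point which is not good. This is less than the number of sets $\Sigma$. So there is a $\Sigma\subset H^\circ$ such that all points of $\psi^{-1}(\Sigma)$ are good for $\cE$. There are $q^{O(e)}$ sets $\Sigma$, and we count the $\cE$ attached to a fixed one.

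Sort these $\cE$ by their $\theta_j$-equivalence classes at the closed points of $\psi^{-1}(\Sigma)$. By Proposition~\ref{prop:jets} and Lemma~\ref{lem:curves}(a), the logarithm to base $q$ of the number of resulting classes is at most
\[
\sum_je^{n-1}(A^{n-1}\cdot Z_j)\frac{(md_j+O(e))^n}{n!\,((e-1)a_j)^{n-1}}+O(e^{n-1}\log m).
\]
This is the main term of the theorem plus $O(m^{n-1/2})$.

Fix one class. The Swan conductors of $\End\cE$ on $C_h$ depend only on the class and on $h$. By Lemmas~\ref{lem:jump} and~\ref{lem:curves}(b), the points $h$ which fail the hypotheses of Proposition~\ref{prop:rigid} lie in a hypersurface of degree $\exp(O(\log^2m))$. There is a point $h$ outside it which is rational over a field $\F_Q$ with $\log_qQ=O(\log^2m)$. Restriction to $C_h$ is injective on the class. Lemma~\ref{lem:count} applies to $C_h$ with
\[
b=O(e^{2n-2}+me^{n-1})=O(m^{n-1/2}),
\]
because $n\ge2$. So the class has at most $q^{O(m^{n-1/2}\log^2m)}$ elements.
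\end{proof}

We return to an arbitrary triple $(\bar X,X,D)$. The next lemma reduces it to the case just treated. Its proof includes the orthogonality argument of \cite[\S4]{BDPP13}.

\begin{Lemma}\label{lem:fujita}
For every $\epsilon>0$ there are a dense open $X'\subset X$, a normal projective compactification $\bar X'$ of $X'$, and an effective ample Cartier divisor $A=\sum_ja_jZ_j$ with support $\bar X'\setminus X'$, such that
\[
\sum_j\frac{d_j^{\,n}}{a_j^{n-1}}(A^{n-1}\cdot Z_j)\le\vol(D)+\epsilon .
\]
Here $d_j$ is the order of $D$ at the valuation defined by $Z_j$.
\end{Lemma}

\begin{proof}
Choose an effective very ample divisor $H_0\ge D$ whose support contains $\bar X\setminus X$, and put $X'=\bar X\setminus H_0$. By continuity of the volume, we can fix an integer $c\ge1$ such that $D'=cD+H_0$ satisfies $c^{-n}\vol(D')<\vol(D)+\epsilon$.

For $i\ge1$, the functions in $H^0(\bar X,\cO(iD'))$ give a closed embedding of $X'$ into an affine space. Let $\bar X_i$ be the normalization of its projective closure and $A_i$ the hyperplane section at infinity. On a normal projective variety dominating $\bar X$ and $\bar X_i$ birationally, the $\Q$-divisor $M=A_i/i$ is nef, and
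\[
H_0\le M\le D'\le(c+1)M.
\]
Fujita's approximation theorem, which holds in every characteristic \cite{Tak07}, \cite[Thm.~3.3]{LM09}, says that $M^n\to\vol(D')$ as $i\to\infty$.

Put $E=D'-M$, and choose $H_1$ on $\bar X$ with $H_1\pm D'$ ample. For rational $0<\tau<1$, we have $M+\tau E=P-P'$ with $P=M+\tau(H_1+D')$ and $P'=\tau(H_1+M)$ nef. Siu's inequality $\vol(P-P')\ge P^n-nP^{n-1}\cdot P'$ \cite[Thm.~2.2.15]{Laz04} gives
\[
\vol(D')\ge\vol(M+\tau E)\ge M^n+n\tau\,M^{n-1}\cdot E-c'\tau^2.
\]
The constant $c'$ is independent of $i$ and $\tau$, since all top intersection numbers of $M$, $H_1$ and $H_1+D'$ are at most $(2H_1)^n$. Letting $i\to\infty$ and then $\tau\to0$, we find that $M^{n-1}\cdot E\to0$.

Let $\mu_j$ and $d'_j$ be the orders of $M$ and $D'$ along the boundary components $Z_j$ of $\bar X_i$. Then $cd_j\le d_j'$ and $1\le d'_j/\mu_j\le c+1$. So $c^n$ times the sum in the statement, formed with $A=A_i$, is at most
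\[
\sum_j\Bigl(\frac{d'_j}{\mu_j}\Bigr)^n\mu_j\,(M^{n-1}\cdot Z_j)\le M^n+n(c+1)^{n-1}M^{n-1}\cdot E .
\]
The right side tends to $\vol(D')$, so any large $i$ will do.
\end{proof}

\begin{Lemma}\label{lem:lower}
One has $N_1(D)\ge q^{h^0(D)-1}$.
\end{Lemma}

\begin{proof}
For an effective $\Q$-divisor $D'$, let $\Lambda(D')$ be the group of $f\in W_s(\F_q(X))$ such that, along every prime divisor of $\bar X$, the number $\|f\|$ formed with the pole order is at most the multiplicity of $D'$. Then
\[
|\Lambda(D')|=\prod_{j=0}^{s-1}q^{h^0(\lfloor D'/p^j\rfloor)}.
\]
For $f\in\Lambda(D)$, each $f_i^{p^{s-1-i}}$ is a section of $\cO(D)$. By \eqref{eq:swan}, $\chi_f$ has ramification bounded by $D$.

If $\chi_f$ is trivial on $X_k$, then $f=(F-1)y+c$ with $c\in W_s(\F_q)$, and $y\in\Lambda(D/p)$ by \eqref{eq:F}. The kernel and the cokernel of $F-1$ on $W_s(\F_q)$ have the same order, so there are at most $|\Lambda(D/p)|$ such $f$. For large $s$ the ratio $|\Lambda(D)|/|\Lambda(D/p)|$ is $q^{h^0(D)-1}$.
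\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Adding trivial summands to a character, or summing $r$ characters, we get from Lemma~\ref{lem:lower}
\[
N_r(mD)\ge q^{h^0(mD)-1},\qquad N_r^{\rm sl}(mD)\ge q^{r(h^0(mD)-1)}/r!.
\]

For the upper bounds, take $X'$, $\bar X'$, $A$ and $d_j$ as in Lemma~\ref{lem:fujita}. Choose $Z^\circ$ inside the domain of definition of $\bar X'\dashrightarrow\bar X$. Restriction from $X$ to $X'$ is injective on isomorphism classes. We have
\[
\Bigl(\sum_i\sigma_i^n\Bigr)^{1/n}\le\sum_i\sigma_i
\qquad\text{and}\qquad
\Bigl(\sum_i\sigma_i^n\Bigr)^{1/n}\le r^{1/n}\max_i\sigma_i .
\]
So Theorem~\ref{thm:upper} applies to $N_r(mD)$ with the numbers $d_j$, and to $N_r^{\rm sl}(mD)$ with the numbers $r^{1/n}d_j$. Letting $\epsilon\to0$ gives both asymptotic formulas.

If $D$ is ample with support $\bar X\setminus X$, apply Theorem~\ref{thm:upper} directly with $A=D$. The sum is then $D^n$, respectively $rD^n$, and $h^0(mD)=D^nm^n/n!+O(m^{n-1})$.
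\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irr}]
The upper bound is part of Theorem~\ref{thm:main}. Over $\F_{q^r}$, Lemma~\ref{lem:lower} gives at least $q^{r(h^0(mD)-1)}$ rank one local systems with slopes bounded by $mD$. Those fixed by the $i$-th power of Frobenius, for a proper divisor $i$ of $r$, number at most $q^{i\,h^0(mD)+o(m^n)}$, by Theorem~\ref{thm:main} over $\F_{q^i}$. This is negligible since $\vol(D)>0$. The others form Frobenius orbits of length $r$. Each orbit induces an irreducible Weil sheaf of rank $r$ on $X$ with slopes bounded by $mD$, and distinct orbits give distinct local systems.
\end{proof}

\section{Some comments}

The assumption $n\ge2$ makes the contribution of Lemma~\ref{lem:count} smaller than that of the jets. On a curve both are linear in the conductor. In higher dimension the automorphic count on $C_h$ disappears into the error term, and this is why the leading term sees only characters.

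We have not treated the case $p\le r$. Wild inertia can then act irreducibly in dimension greater than one, and Section~\ref{sec:loc} would need a substitute for the presentation \eqref{eq:pres}. The main difficulty is to keep the exact exponent in Proposition~\ref{prop:jets}.

Finally, let $N_r^{\rm irr}(mD)$ be the number of irreducible Weil sheaves of rank $r$, up to twist, with ramification (rather than slopes) bounded by $mD$. Assume $\vol(D)>0$. By Theorem~\ref{thm:main}, and by Corollary~\ref{cor:irr} applied to $\lfloor m/r\rfloor D$, every limit point of $n!\,m^{-n}\log_qN_r^{\rm irr}(mD)$ lies between $r^{1-n}\vol(D)$ and $\vol(D)$. This determines the order of growth but not the constant. The lower value comes from sheaves whose slopes are all of the same size. Is it the true limit?

\end{document}
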